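\documentclass[12pt]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb}
\usepackage{algorithm,algorithmic}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\dist}{\mathsf{d}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[DSMC with a fixed number of particles per cell]{Direct simulation Monte Carlo \\
with a fixed number of particles per cell}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The direct simulation Monte Carlo method for the space-dependent Boltzmann equation is analyzed as a random-batch method whose batches are the grid cells. It is proved that the method converges when the mesh size $h$ and the time step size tend to zero while the mean number of particles per cell stays fixed. In this regime, the collision rate in a cell does not concentrate, and the convergence comes from averaging in time. On every time interval on which the Boltzmann equation has a regular solution, all but an expected fraction $h^{1/4-o(1)}$ of the particles can be coupled to coincide with an independent sample of that solution. Hard spheres are covered, without velocity cutoff or smallness condition. The same estimate is shown for the random pairing of Nanbu and Babovsky.
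\end{abstract}

\maketitle

\section{Introduction}

Bird's direct simulation Monte Carlo (DSMC) method \cite{Bir94} is the standard tool for computing rarefied gas flows. Particles fly freely for a short time, are sorted into the cells of a grid, and collide at random with particles of the same cell. In practice, a cell holds a few tens of particles or fewer, however fine the grid is. The classical convergence proofs of Babovsky and Illner \cite{BaIl89} and of Wagner \cite{Wag92} concern the opposite situation, in which the number of particles per cell tends to infinity and every cell obeys the law of large numbers. To our knowledge, it has remained open whether DSMC converges to the Boltzmann equation when the grid is refined at a fixed number of particles per cell.

The random-batch method of Jin, Li, and Liu \cite{JLL20}, extended to several species by Daus, Fellner, and J\"ungel \cite{DFJ21}, suggests that it does. There, particles interact only within small batches, with a weight that makes the interaction unbiased. The error in a single step has a variance of order one, but the errors of successive steps average out. In this paper, we apply this principle to the cells of DSMC and obtain convergence at an algebraic rate. The main difficulty is that the batches are not drawn afresh. They are determined by the positions of the particles, so the reshuffling must be provided by the dynamics.

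\subsection{Setting}

We consider the Boltzmann equation on $\X=\T^3\times\R^3$, where $\T=\R/\mathbb{Z}$:
\begin{gather}
  \partial_t f+v\cdot\nabla_x f=Q(f), \label{1.eq} \\
  Q(f)(x,v)=\int_{\R^3}\int_{\mathbb{S}^2}B(v-v_*,\sigma)
  \big(f(x,v')f(x,v_*')-f(x,v)f(x,v_*)\big)\d\sigma\d v_*. \nonumber
\end{gather}
The velocities after a collision with parameter $\sigma$ are
\begin{equation}\label{1.coll}
  v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\quad
  v_*'=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma .
\end{equation}
For hard spheres, $B$ is a multiple of $|v-v_*|$.

\subsection{DSMC as a random-batch method}

We divide $\T^3$ into cubic cells of side $h$ and set $t_m=m\tau$, where $\tau>0$ is the time step size. The method uses $N$ particles, so the mean number of particles per cell is
$$
  n=Nh^3.
$$
The state of the $i$th particle after $m$ steps is $Z_i^m=(X_i^m,V_i^m)\in\X$. The steps are described in Algorithm \ref{algo}. The collision stage is a Markov jump process, which can be sampled exactly by acceptance--rejection; see \cite{RjWa05}.

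\begin{algorithm}[ht]
\caption{(DSMC method)}\label{algo}
\begin{algorithmic}[1]
\FOR{$m=1,\ldots,\lfloor T/\tau\rfloor$}
\STATE {\em Collision stage.} Freeze the positions for a time $\tau$. During this time, every unordered pair of particles in the same cell collides according to \eqref{1.coll} at the rate $n^{-1}B(v-v_*,\sigma)\d\sigma$.
\STATE {\em Transport.} Replace every state $(x,v)$ by $(x+\tau v,v)$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

The cells are the batches, and $1/n$ plays the role of the batch weight in \cite{DFJ21}. If the particles were independent with density $f$, the mean collision rate of a particle would be the cell average of the Boltzmann collision frequency, up to the factor $1-1/N$. However, the standard deviation of this rate is of order $n^{-1/2}$, which does not tend to zero when $n$ is fixed.

\subsection{Main result}

We write $z=(x,v)$ and $y=(x_*,v_*)$ for points of $\X$ and set $\br{v}=(1+|v|^2)^{1/2}$ and $\ell=\log(1/h)$. Our hypotheses are as follows.

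\renewcommand{\labelenumi}{(A\theenumi)}
\begin{enumerate}
\item Collision kernel: $B$ is a measurable function of $|v-v_*|$ and $\sigma\cdot(v-v_*)/|v-v_*|$, and $0\le B\le B_0(1+|v-v_*|)$.
\item Solution: $f\ge 0$ solves \eqref{1.eq} on $[0,T]$, has unit mass, and satisfies $f+|\nabla_xf|\le A_0M$, where $M(z)=M(v)=e^{-\beta|v|^2}$ and $A_0,\beta>0$.
\item Discretization: $1/h\ge 3$ is an integer and, for some $\kappa\ge 4$,
$$
  h/\kappa\le\tau\le\kappa h,\quad n\ge 1/\kappa,\quad N\le h^{-\kappa}.
$$
\item Initial data: $Z_1^0,\ldots,Z_N^0$ are independent with density $f(0)$.
\end{enumerate}

The constants $B_0$, $A_0$, $T$, and $\kappa$ may be arbitrarily large. In particular, (A3) admits any fixed value of $n$, even $n<1$. Solutions satisfying (A2) exist for all times, for instance, for hard spheres and smooth data near a Maxwellian \cite{Uka74}. Throughout, $C>0$ denotes constants depending only on $B_0$, $A_0$, $\beta$, $T$, and $\kappa$.

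\begin{theorem}[Error estimate]\label{thm.main}
Assume (A1)--(A4) and let $t_m\le T$. Then $(Z_1^m,\ldots,Z_N^m)$ can be coupled with independent random variables $Y_1,\ldots,Y_N$ with density $f(t_m)$ such that
\begin{equation}\label{1.main}
  \Prob(Z_i^m\neq Y_i)\le Ch^{1/4}\exp\bigg(\frac{C\ell}{\sqrt{\log\ell}}\bigg),
  \quad i=1,\ldots,N.
\end{equation}
Consequently, for every $\varepsilon>0$, there is a constant $C_\varepsilon$, independent of $N$, $h$, $\tau$, and $m$, with the following properties. The law of $(Z_1^m,\ldots,Z_k^m)$ is within $C_\varepsilon kh^{1/4-\varepsilon}$ of $f(t_m)^{\otimes k}$ in total variation for all $k\le N$, and every measurable function $\varphi$ with $|\varphi(z)|\le 1+|v|^2$ satisfies
\begin{equation}\label{1.obs}
  \E\bigg|\frac1N\sum_{i=1}^N\varphi(Z_i^m)-\int_\X\varphi f(t_m)\d z\bigg|
  \le C_\varepsilon h^{1/4-\varepsilon}.
\end{equation}
\end{theorem}

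Estimate \eqref{1.obs} includes the mass, momentum, and energy in any region of space. The bound contains no term such as $1/n$. Transport is essential for this: without it, a particle that is alone in its cell would never collide, and for fixed $n$, a positive fraction of the particles are alone.

The proof groups the time steps into blocks of length $\delta=h^{1/4}$. During a block, a particle visits about $\delta/h$ cells. The collision rate accumulated along its path therefore has a mean of order $\delta$ and a variance of order $\delta h$. This is the averaging in time. We deduce from it, by Stein's method, that a Poisson configuration is still Poisson after one block, up to $O(N\delta^2)$ particles. Independence can thus be restored after each block at a small cost.

The particles that are changed in this way form the error process. We know nothing about their location, and they pass the error on to the particles they hit. We must show that their number grows at a rate $o(\ell)$. For fixed $n$, the fullest cells contain about $\ell/\log\ell$ particles and the largest speeds are about $\sqrt\ell$, so the obvious bound is too large. We prove that no path of moderate speed can spend much time in cells with more than $C\sqrt{\ell/\log\ell}$ times the mean number of particles, and we control the speeds by the conservation of energy. This leads to the growth rate $C\ell/\sqrt{\log\ell}$ in \eqref{1.main}.

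\subsection{Link to related problems}

For a fixed grid, the limit $N\to\infty$ leads to a Boltzmann equation with delocalized collisions \cite{Wag92,RjWa05}. Graham and M\'el\'eard \cite{GrMe97} proved rates in total variation for such models with bounded kernels. Their constants are exponential in the bound for the kernel, which is of order $h^{-3}$ here. Accordingly, the joint limit of M\'el\'eard \cite{Mel98}, for small data, uses an interaction range that shrinks only logarithmically in $N$.

The closest earlier result known to us is due to Rezakhanlou \cite{Rez04}. He studied a continuous-time system without cells, in which nearby particles collide with a small probability, and his scaling allows for a bounded number of particles in the interaction range. He obtained renormalized solutions by compactness. His result needs no regular solution, but it gives no rate. For deterministic hard spheres, Deng, Hani, and Ma \cite{DHM24} derived \eqref{1.eq} on the whole lifespan of a regular solution. They also cut time into short layers, but they use cumulant expansions in the Boltzmann--Grad scaling, which would correspond to $N\sim h^{-2}$. Neither result applies to Algorithm \ref{algo}.

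The interpretation of binary collision schemes as random-batch methods with batches of size two is known; see \cite{DLXY25}, and \cite{CHL26} for rates in the case of the Landau equation with Maxwellian molecules. In the space-homogeneous setting, the partners are drawn at random from the whole ensemble, and our difficulty does not arise.

Several of our tools are borrowed. Poisson process approximation by Stein's method goes back to Barbour and Brown \cite{BaBr92}. We use it with conditional intensities, as in \cite{ScSt14}, and with the transport distance of \cite{DST16}. Adding a thin layer of extra points is the sprinkling device of percolation theory, and Lemma \ref{lem.occ} is in the spirit of the bounds for greedy lattice animals \cite{CGGK93}.

We do not claim that the exponent $1/4$ is optimal. Boundaries, kernels without angular cutoff, the no-time-counter variant of the collision stage, and the range $h^{-2}\ll N\ll h^{-3}$ are not treated.

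Section \ref{sec.cons} contains the consistency estimates for one block. The error process is controlled in Section \ref{sec.est}, and the proof of Theorem \ref{thm.main} is completed in Section \ref{sec.proof}. In Section \ref{sec.pair}, we extend the theorem to random pairing within the cells. Appendix \ref{app} lists the facts on Poisson processes that we need.


\section{Consistency}\label{sec.cons}

We may assume that $h$ is small, since \eqref{1.main} is otherwise trivial for large $C$. A configuration is a finite counting measure on $\X$, and $[z]$ is the unit mass at $z$. The distance $\dist(\xi,\eta)=|\xi-\eta|(\X)$ counts the points that belong to only one of two configurations. For random configurations, $\W(\xi,\eta)$ is the minimum of $\E\dist(\xi,\eta)$ over all couplings of their laws. It satisfies the triangle inequality. We write $\Poi(\lambda)$ for a Poisson process with intensity $\lambda(z)\d z$.

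Set $\delta=h^{1/4}$ and $J=\lfloor\delta/\tau\rfloor$. In Sections \ref{sec.cons} and \ref{sec.est}, we fix a block of $J'\le J$ steps that starts at a grid time $t$, with $t+J'\tau\le T$. Its collision stages are numbered $m=0,\ldots,J'-1$.

Let $S_s(x,v)=(x+sv,v)$. A particle whose state during stage $m$ is $S_{m\tau}z$ is said to have the {\em label} $z$. Labels change only in collisions. For a cell $c$, let
$$
  A(m,c)=\{z\in\X:\ x+m\tau v\in c\}.
$$
We set $\chi_m(z,y)=1$ if $z,y\in A(m,c)$ for some $c$, and $\chi_m(z,y)=0$ otherwise. A collision during stage $m$ turns the labels $z$, $y$ into
$$
  z'=(x+m\tau(v-v'),v'),\quad y'=(x_*+m\tau(v_*-v_*'),v_*').
$$
With $\sigma'=(v-v_*)/|v-v_*|$, the map $(z,y,\sigma)\mapsto(z',y',\sigma')$ is the usual exchange of pre- and post-collisional variables, conjugated by $S_{m\tau}$. It is a measure-preserving involution, and it leaves $\chi_m$, $B$, and $M(z)M(y)$ unchanged.

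We define the densities
$$
  g=f(t)+\delta M,\quad \widehat g=f(t+J'\tau)\circ S_{J'\tau}+\delta M,
$$
so that $\delta M\le g\le CM$. With $a_m(z,y,\sigma)=(\tau/n)\chi_m(z,y)B(v-v_*,\sigma)$, we set
$$
  p(z,y)=\sum_m\int a_m\d\sigma,\quad
  q(z,y)=N^2\sum_m\int a_m\,g(z')g(y')\d\sigma .
$$
The function $p$ is symmetric, and
\begin{equation}\label{2.q}
  q(z,y)\le CN^2p(z,y)M(z)M(y).
\end{equation}
Finally, let $\eta=\Poi(Ng)$ and
$$
  P(z)=\sum_{y\in\eta}p(z,y),\quad
  \Psi(z)=Ng(z)(1-P(z))+\sum_{y\in\eta}\frac{q(z,y)}{Ng(y)}.
$$
The two sums are the loss and gain terms accumulated along the free path with label $z$. The first lemma quantifies how transport reshuffles the batches.

\begin{lemma}\label{lem.mix}
For all stages $m$, $m'$ and all cells $c$, $c'$,
$$
  \int_{A(m,c)\cap A(m',c')}\br{v}^2M\d z\le Ch^3(1+|m-m'|)^{-3}.
$$
\end{lemma}

\begin{proof}
The case $m=m'$ is clear. Let $j=|m-m'|\ge 1$ and fix $x+m\tau v\in c$. The condition $x+m'\tau v\in c'$ confines $v$ to a periodic array of cubes with side $h/(j\tau)\le\kappa/j$ and period $1/(j\tau)\ge 1$. The suprema of $\br{v}^2M$ over these cubes have a bounded sum, so the integral in $v$ is at most $Cj^{-3}$. Integration over $c$ gives the factor $h^3$.
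\end{proof}

\begin{proposition}[Consistency]\label{prop.cons}
For all $z\in\X$,
\begin{gather}
  N\int p(z,y)M(y)\d y\le C\delta\br{v},\quad
  N\int p(z,y)^2M(y)\d y\le C\delta h\br{v}^2, \label{2.p} \\
  |\E\Psi(z)-N\widehat g(z)|\le CN\delta^2\br{v}^3M,\quad
  \operatorname{Var}\Psi(z)\le CN^2h\br{v}^2M^2. \label{2.Psi}
\end{gather}
In particular, $\E P(z)\le C\delta\br{v}$ and $\E P(z)^2\le C\delta^2\br{v}^2$.
\end{proposition}

\begin{proof}
{\em Step 1: Proof of \eqref{2.p}.} For fixed $z$ and $v_*$, the measure $h^{-3}\chi_m(z,y)\d x_*$ has unit mass. This gives the first bound. Since $p\le C(\tau/n)\br{v}\br{v_*}\sum_m\chi_m$, Lemma \ref{lem.mix} yields
$$
  N\int p^2M\d y\le\frac{CN\tau^2h^3}{n^2}\br{v}^2\sum_{m,m'}(1+|m-m'|)^{-3}
  \le\frac{C\tau\delta}{n}\br{v}^2\le C\delta h\br{v}^2.
$$
The bounds for $P$ follow from \eqref{A.var} and $h\le\delta$.

{\em Step 2: The expectation.} By \eqref{A.var},
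$$
  \frac{\E\Psi(z)}{N}-g(z)=\tau\sum_m h^{-3}\iint\chi_mB\big(g(z')g(y')-g(z)g(y)\big)\d\sigma\d y.
$$
If $\chi_m(z,y)=1$, the spatial components of $y$, $z'$, and $y'$ lie within $C\delta\br{v}\br{v_*}$ of $x$. In view of (A2) and $M(v')M(v_*')=M(v)M(v_*)$, replacing $g$ by $f(t,x,\cdot)$ changes the bracket by at most $C\delta\br{v}\br{v_*}M(v)M(v_*)$. Hence, the right-hand side equals $J'\tau Q(f(t))(z)+O(\delta^2\br{v}^2M)$.

On the other hand, \eqref{1.eq} shows that $|\partial_tf|\le C\br{v}M$ and
$$
  \widehat g(z)-g(z)=\int_0^{J'\tau}Q(f(t+s))(x+sv,v)\d s.
$$
For $w\in\{v,v_*,v',v_*'\}$ and $0\le s\le J'\tau$, we have
$$
  |f(t+s,x+sv,w)-f(t,x,w)|\le C\delta\br{v}\br{v_*}M(w).
$$
Thus, $\widehat g(z)-g(z)=J'\tau Q(f(t))(z)+O(\delta^2\br{v}^3M)$, and the first bound in \eqref{2.Psi} follows.

{\em Step 3: The variance.} We use \eqref{A.var}, \eqref{2.q}, $g\ge\delta M$, and \eqref{2.p}:
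\begin{align*}
  \operatorname{Var}\Psi(z)&\le 2N^3g(z)^2\int p^2g\,\d y+2\int\frac{q(z,y)^2}{Ng(y)}\d y \\
  &\le\frac{CN^3M(z)^2}{\delta}\int p^2M\d y\le CN^2h\br{v}^2M(z)^2. \qedhere
\end{align*}
\end{proof}

We now introduce the {\em reference process}. It starts from $\eta$ and follows Algorithm \ref{algo}, except that every particle collides at most once during the block. A particle is {\em fresh} before its collision and {\em spent} afterwards. We denote by $\eta^+$ the configuration of labels at the end of the block.

The process can be constructed as follows. Given $\eta$, attach to each unordered pair $\{z,y\}\subset\eta$ an independent Poisson process of {\em proposals} $(m,\sigma)$ with intensity $a_m(z,y,\sigma)\d\sigma$. Give each proposal a uniform time within its stage. Go through the proposals chronologically, and execute those for which both particles are still fresh. By \eqref{2.p}, the expected number of proposals is at most $CN\delta$. Hence, the number $N_s$ of spent particles at the end of the block satisfies
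\begin{equation}\label{2.spent}
  \E N_s\le CN\delta.
\end{equation}

\begin{lemma}[Local error]\label{lem.loc}
It holds that $\W(\eta^+,\Poi(N\widehat g))\le CN\delta^2$.
\end{lemma}

\begin{proof}
{\em Step 1: Removal of large components.} The proposals are the edges of a multigraph on $\eta$. Let $I$ be the set of isolated vertices. We call an edge {\em simple} if its endpoints belong to no other edge. Simple edges are executed, so
$$
  \xi:=\sum_{z\in I}[z]+\sum_{\text{simple edges}}([z']+[y'])\le\eta^+.
$$
Every vertex that is neither isolated nor on a simple edge has degree at least two or is adjacent to such a vertex. Therefore, $\dist(\xi,\eta^+)\le 2\sum_{z\in\eta}\deg z\,(\deg z-1)$. A point $z$ added to $\eta$ has, given $\eta$, a Poisson degree with mean $P(z)$. The Mecke formula \eqref{A.mecke} gives
$$
  \E\dist(\xi,\eta^+)\le 2N\int g(z)\E P(z)^2\d z\le CN\delta^2.
$$
By Lemma \ref{lem.stein}, it remains to show that, for every measurable $F$ with $|F|\le 1$,
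\begin{equation}\label{2.goal}
  \E\sum_{z\in\xi}F(z,\xi-[z])=N\E\int F(z,\xi)\widehat g(z)\d z+O(N\delta^2).
\end{equation}

{\em Step 2: Isolated vertices.} A point $z$ added to $\eta$ is isolated with conditional probability $e^{-P(z)}$, and in this case the rest of the graph is unchanged. Hence, whenever $H$ is bounded by an $Ng$-integrable function of $z$,
\begin{equation}\label{2.iso}
  \E\sum_{z\in I}H(z,\xi-[z])=N\int g(z)\E\big(e^{-P(z)}H(z,\xi)\big)\d z.
\end{equation}
We choose $H=F$ and use $|e^{-P}-1+P|\le P^2$. The isolated vertices then contribute
$$
  \E\int F(z,\xi)Ng(z)(1-P(z))\d z+O(N\delta^2)
$$
to the left-hand side of \eqref{2.goal}.

{\em Step 3: Simple edges.} By the Mecke formula for ordered pairs, the remaining points of $\xi$ contribute
$$
  N^2\sum_m\iiint g(z)g(y)a_m\,
  \E\big(e^{-p(z,y)-P(z)-P(y)}F(z',\xi+[y'])\big)\d\sigma\d z\d y.
$$
Dropping the exponential causes an error of at most
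$$
  N^2\iint g(z)g(y)p(z,y)\big(p(z,y)+\E P(z)+\E P(y)\big)\d z\d y\le CN\delta^2.
$$
After the change of variables $(z,y,\sigma)\mapsto(z',y',\sigma')$, the contribution becomes
\begin{equation}\label{2.pair}
  \iint q(z,y)\E F(z,\xi+[y])\d z\d y+O(N\delta^2).
\end{equation}
We now regard the partner $y$ as an isolated vertex. Formula \eqref{2.iso}, with
$$
  H(y,\omega)=\frac{1}{Ng(y)}\int q(z,y)F(z,\omega+[y])\d z,
$$
shows that
$$
  \E\int F(z,\xi)\sum_{y\in I}\frac{q(z,y)}{Ng(y)}\d z
  =\iint q(z,y)\E\big(e^{-P(y)}F(z,\xi+[y])\big)\d z\d y.
$$
Replacing $I$ by $\eta$ on the left and dropping $e^{-P(y)}$ on the right each cause an error of at most $\iint q(z,y)\E P(y)\d z\d y$. This is bounded by $CN\delta^2$, because of \eqref{2.q} and \eqref{2.p}. Thus, \eqref{2.pair} equals
$$
  \E\int F(z,\xi)\sum_{y\in\eta}\frac{q(z,y)}{Ng(y)}\d z+O(N\delta^2).
$$

{\em Step 4: Averaging in time.} By Steps 2 and 3, the left-hand side of \eqref{2.goal} equals $\E\int F(z,\xi)\Psi(z)\d z+O(N\delta^2)$. Since $\sqrt h=\delta^2$, estimates \eqref{2.Psi} imply that $\int\E|\Psi-N\widehat g|\d z\le CN\delta^2$. This proves \eqref{2.goal}.
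\end{proof}


\section{Control of the error process}\label{sec.est}

We first bound the number of reference particles that an arbitrary path can meet. Let $O(m,c)=\eta(A(m,c))/n$. Then cell $c$ contains at most $nO(m,c)$ fresh particles during stage $m$. With constants $C_1,C_2\ge 1$ to be chosen, we set
\begin{equation}\label{3.par}
  V=C_1\sqrt\ell,\quad L=C_2\sqrt{\frac{\ell}{\log\ell}},\quad
  \theta=\frac{1}{40\kappa},\quad W=\lfloor L^{\theta L}\rfloor .
\end{equation}
Since $\log W$ is of order $\sqrt{\ell\log\ell}$, the number $W$ grows faster than every power of $\ell$ and more slowly than every power of $1/h$. In particular, $W\tau\le\delta$. A {\em window} is a set of at most $W$ consecutive stages.

\begin{lemma}[Occupation of the cells]\label{lem.occ}
There are constants $C_1$, $C_2$, and $K$ such that, for small $h$, the following statements hold simultaneously with probability at least $1-N^{-4}$.
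\begin{enumerate}[\rm (i)]
\item All speeds in the reference process are at most $V$.
\item $O(m,c)\le\ell$ for all $m$ and $c$.
\item No cell ever contains more than $Kn$ spent particles.
\item For every window and every cell $c_0$, the window contains at most $W/\ell^2$ stages $m$ such that $O(m,c)>L$ for some cell $c$ within distance $W\ell^2\tau$ of $c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N^{-4}\ge h^{4\kappa}$, it suffices to show that each statement fails with probability at most $Ch^{4\kappa+1}$. There are at most $Ch^{-4}$ pairs $(m,c)$, and $\E\eta(A(m,c))\le C_0n$ for some constant $C_0$.

{\em Step 1: Statements (i) and (ii).} The probability that $\eta$ has a point with $|v|>V/\sqrt2$ is at most $CNe^{-\beta V^2/4}$, which is small enough for large $C_1$. Otherwise, all speeds after one collision are at most $V$. By \eqref{A.tail}, statement (ii) fails with probability at most $Ch^{-4}(eC_0/\ell)^{\ell/\kappa}$, which is smaller than any power of $h$.

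{\em Step 2: Statement (iii).} Fix $(m,c)$. The expected number of proposals with an outgoing label in $A(m,c)$ is at most
$$
  \mu=\int_{A(m,c)}\int q(z,y)\d y\d z\le C\delta n,
$$
by \eqref{2.q} and \eqref{2.p}. If $c$ contains more than $Kn$ spent particles during stage $m$, then there are $k=\lceil Kn/2\rceil$ such proposals with pairwise disjoint endpoints. By \eqref{A.mecke}, this has probability at most $\mu^k/k!\le(C\delta/K)^k$. For large $K$, the bound is at most $\delta^{K/(2\kappa)}\le h^{4\kappa+5}$.

{\em Step 3: Statement (iv).} Set $R=\lfloor\theta L\rfloor$ and $s=W/(2R\ell^2)$. For small $h$, we have $s\ge W^{5/6}$. Suppose that (iv) fails for some window and some $c_0$. Selecting stages from left to right, we find $R$ stages $m_1,\ldots,m_R$ in the window, at mutual distances at least $s$, and cells $c_1,\ldots,c_R$ within distance $W\ell^2\tau$ of $c_0$, such that each set $A_r=A(m_r,c_r)$ contains more than $Ln$ points of $\eta$. The number of possible choices of all these stages and cells is at most
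$$
  Ch^{-4}\big(CW(W\ell^2)^3\big)^R\le Ch^{-4}W^{5R}.
$$
Fix one choice, and let $D_1=\bigcup_rA_r$ and $D_2=\bigcup_{r\neq r'}(A_r\cap A_{r'})$. If $\eta(D_2)<Ln/2$, each $A_r$ contains more than $Ln/2$ points that lie in no other $A_{r'}$. Thus,
$$
  \eta(D_2)\ge Ln/2\quad\mbox{or}\quad\eta(D_1)\ge RLn/2.
$$
We have $\E\eta(D_1)\le C_0Rn$ and, by Lemma \ref{lem.mix}, $\E\eta(D_2)\le CR^2s^{-3}n\le W^{-2}n$. According to \eqref{A.tail}, the two events have probabilities at most
$$
  \Big(\frac{2e}{LW^2}\Big)^{L/(2\kappa)}\le W^{-L/\kappa}\quad\mbox{and}\quad
  \Big(\frac{2eC_0}{L}\Big)^{RL/(2\kappa)}\le L^{-RL/(4\kappa)},
$$
respectively. The choice of $\theta$ ensures that $W^{5R}\le W^{L/(8\kappa)}$ and $W^{5R}\le L^{RL/(8\kappa)}$. Hence, (iv) fails with probability at most
$$
  Ch^{-4}\big(W^{-7L/(8\kappa)}+L^{-RL/(8\kappa)}\big)\le Ch^{-4}\exp(-c_\kappa L^2\log L),
$$
where $c_\kappa>0$ depends only on $\kappa$. Since $L^2\log L\ge C_2^2\ell/3$ for small $h$, it remains to choose $C_2$ large.
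\end{proof}

The next lemma is deterministic. We parametrize the collision stages by $s\in[0,J'\tau]$.

\begin{lemma}\label{lem.path}
Let (ii) and (iv) of Lemma \ref{lem.occ} hold. Let $U$ be a finite set of particles with arbitrary velocities $v_u(s)$, which are at rest during the stages and move by $\tau v_u$ between them. Assume that at all times, including the instants of transport,
\begin{equation}\label{3.en}
  \sum_{u\in U}|v_u(s)|^2\le 2V^2|U|.
\end{equation}
If $O_u(s)$ denotes the value of $O$ for the current stage and the cell containing $u$, then
$$
  \sum_{u\in U}\int_0^{J'\tau}(V+|v_u(s)|)(O_u(s)+K)\d s\le C\delta VL|U|.
$$
\end{lemma}

\begin{proof}
We split the block into at most $2\delta/(W\tau)$ windows and consider one of them. A particle is called fast if the squares of its transport velocities in the window add up to more than $W\ell^4$. By \eqref{3.en}, at most $2V^2|U|/\ell^4\le|U|/\ell^2$ particles are fast. Any other particle travels at most the distance $W\ell^2\tau$, so by (iv), it has $O_u>L$ in at most $W/\ell^2$ stages. Therefore, the set of pairs $(u,s)$ with $O_u(s)>L$ has measure at most $2W\tau|U|/\ell^2$. By (ii), \eqref{3.en}, and the Cauchy--Schwarz inequality, it contributes at most
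$$
  (\ell+K)\big(2W\tau|U|/\ell^2\big)^{1/2}\big(6W\tau V^2|U|\big)^{1/2}\le CW\tau V|U|.
$$
The remaining pairs contribute at most $3(L+K)W\tau V|U|$, again by \eqref{3.en}. We conclude by summing over the windows.
\end{proof}

Let $\zeta$ be the configuration of Algorithm \ref{algo} at the start of the block, and let $\zeta^+$ be its configuration of labels at the end.

\begin{proposition}[Stability]\label{prop.stab}
For small $h$,
$$
  \W(\zeta^+,\eta^+)\le(1+C\delta VL)\W(\zeta,\eta)+CN\delta^2\ell^{3/2}.
$$
\end{proposition}

\begin{proof}
{\em Step 1: The error process.} We couple $\zeta$ and $\eta$ optimally. Each common point defines a {\em matched} particle, which has one copy in each system. All other particles are unmatched. Two matched particles that are both fresh collide simultaneously in the two systems, with the same parameter $\sigma$. All other collisions occur independently in the two systems. When a matched particle takes part in one of them, its two copies become unmatched for the rest of the block. Each system then has its correct law, and the two copies of a matched particle always have the same state.

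Let $U$ be the set of particles of both systems that are unmatched at the end of the block. Then $\dist(\zeta^+,\eta^+)\le|U|$. Matches are lost in two kinds of events:
\begin{enumerate}[\rm (a)]
\item a matched particle collides with an unmatched particle of the same system;
\item two matched particles that are not both fresh collide in the DSMC system.
\end{enumerate}
Denoting the time integrals of the rates of these events by $\Lambda_a$ and $\Lambda_b$, we obtain
\begin{equation}\label{3.U}
  \E|U|\le\W(\zeta,\eta)+2\E\Lambda_a+4\E\Lambda_b.
\end{equation}

{\em Step 2: The energy.} Let $e(\omega)=\sum_{z\in\omega}|v|^2$. Both systems conserve $e$. Hence, $e(\zeta)$ is a sum of $N$ independent, identically distributed variables with an exponential moment and mean $e_0=\int|v|^2f(0)\d z$. Equation \eqref{1.eq} also conserves the energy, so
$$
  \E e(\eta)=Ne_0+N\delta\int|v|^2M\d z.
$$
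Chernoff's bound, applied to $e(\zeta)$ and $e(\eta)$ separately, gives
$$
  \Prob(e(\zeta)>e(\eta))\le 2\exp(-N\delta^2/C)\le N^{-4}.
$$
Let $\G$ be the event that $e(\zeta)\le e(\eta)$ and that (i)--(iv) of Lemma \ref{lem.occ} hold. Then $\Prob(\G^c)\le 2N^{-4}$.

We claim that $U$ satisfies \eqref{3.en} on $\G$. At any time, the matched particles carry the same energy in both systems. The energy of the currently unmatched DSMC particles is therefore at most that of the currently unmatched reference particles, which is at most $V^2|U|$. Every other member of $U$ has the state of a reference particle and thus a speed of at most $V$. This proves the claim.

{\em Step 3: The rates.} On $\G$, cell $c$ contains at most $n(O(m,c)+K)$ reference particles during stage $m$, and hence at most that many matched particles. By (A1) and Lemma \ref{lem.path},
$$
  \Lambda_a\le C\sum_{u\in U}\int_0^{J'\tau}(V+|v_u|)(O_u+K)\d s\le C\delta VL|U|\quad\mbox{on }\G.
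$$
Each event of type (b) involves a spent particle, so $\Lambda_b\le C\delta V(\ell+K)N_s$ on $\G$. By \eqref{2.spent}, $\E(\Lambda_b1_\G)\le CN\delta^2\ell^{3/2}$.

On $\G^c$, we use $\Lambda_a+\Lambda_b\le C\Xi^2$, where $\Xi=\sum_{z\in\zeta+\eta}(1+|v|^2)$. Since $\E\Xi^4\le CN^4$, the Cauchy--Schwarz inequality gives $\E(\Xi^21_{\G^c})\le C\le CN\delta^2$. Inserting these bounds into \eqref{3.U}, we arrive at
$$
  \E|U|\le\W(\zeta,\eta)+C\delta VL\,\E|U|+CN\delta^2\ell^{3/2}.
$$
As $\E|U|$ is finite and $\delta VL\to0$ for $h\to0$, the proposition follows.
\end{proof}


\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

{\em Step 1: Iteration over the blocks.} We divide the first $m$ steps into blocks of $J$ steps, the last of which may be shorter. There are at most $2T/\delta+1$ blocks. Let $T_k$ be the time at the end of the $k$th block, with $T_0=0$. Let $\zeta_k$ be the DSMC configuration at that time, and set
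$$
  w_k=\W\big(\zeta_k,\Poi(N(f(T_k)+\delta M))\big).
$$
The map $S_{J'\tau}$ turns the labels at the end of a block into the actual states. It preserves $\dist$, the Lebesgue measure, and $M$. Lemma \ref{lem.loc}, Proposition \ref{prop.stab}, and the triangle inequality therefore give
$$
  w_{k+1}\le(1+C\delta VL)w_k+CN\delta^2\ell^{3/2}.
$$
By \eqref{A.iid} and (A3), $w_0\le\sqrt N+CN\delta\le CN\delta$. The discrete Gronwall lemma yields
$$
  w_k\le CN\delta\ell^{3/2}e^{CVL}\le CNh^{1/4}\exp\big(C\ell/\sqrt{\log\ell}\big).
$$

{\em Step 2: Proof of \eqref{1.main}.} We apply \eqref{A.iid} once more at time $t_m$. It follows that the DSMC configuration can be coupled with a sample of $N$ independent points with density $f(t_m)$ such that the expected distance satisfies the same bound as $w_k$. We pair equal points with each other, pair the remaining points arbitrarily, and list the $N$ pairs in uniformly random order. Both the DSMC vector and the independent sample are exchangeable, so the two lists have the required laws. The probability that the $i$th entries differ is the expected distance divided by $2N$. This proves \eqref{1.main}.

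{\em Step 3: Marginals and observables.} For every $\varepsilon>0$, the right-hand side of \eqref{1.main} is at most $C_\varepsilon h^{1/4-\varepsilon}$. The bound for the marginals follows by a union bound. Write $Y_i=(\widetilde X_i,\widetilde V_i)$ and $D_i=\{Z_i^m\neq Y_i\}$. Exchangeability and the conservation of energy give $\E|V_i^m|^2=e_0=\E|\widetilde V_i|^2$. The two velocities agree outside $D_i$, so
$$
  \E\big(|V_i^m|^21_{D_i}\big)=\E\big(|\widetilde V_i|^21_{D_i}\big)\le C_\varepsilon\Prob(D_i)^{1-\varepsilon},
$$
by H\"older's inequality and (A2). After renaming $\varepsilon$, we obtain $\E|\varphi(Z_i^m)-\varphi(Y_i)|\le C_\varepsilon h^{1/4-\varepsilon}$. The sampling error of $N^{-1}\sum_i\varphi(Y_i)$ is at most $CN^{-1/2}\le Ch^{3/2}$. This shows \eqref{1.obs} and completes the proof. \qed


\section{Random pairing within the cells}\label{sec.pair}

In the scheme of Nanbu and Babovsky \cite{Bab86,BaIl89}, each cell is divided further into random batches of size two. We consider the following version. In a cell with $k\ge 2$ particles, choose $\lfloor k/2\rfloor$ disjoint pairs uniformly at random. A given pair is chosen with probability $1/k'$, where $k'=k-1$ for even $k$ and $k'=k$ for odd $k$. Each chosen pair collides once, with a parameter in $\d\sigma$, with probability
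\begin{equation}\label{5.prob}
  (k'\tau/n)B(v-v_*,\sigma)\d\sigma .
\end{equation}
If the total mass of \eqref{5.prob} exceeds one, it is normalized to one. The weight $k'$ compensates for the pairs that are not chosen.

\begin{theorem}\label{thm.pair}
Assume (A1)--(A4) and $n\le\kappa$. Then Theorem \ref{thm.main} remains true when the collision stage of Algorithm \ref{algo} is replaced by random pairing.
\end{theorem}

\begin{proof}
The scheme is exchangeable and conserves the energy. Section \ref{sec.cons} and Lemmas \ref{lem.occ} and \ref{lem.path} do not depend on it. Hence, only the coupling in Proposition \ref{prop.stab} must be replaced. We keep the reference process and construct the coupling stage by stage, independently in each cell.

{\em Step 1: A single cell.} We condition on the past. Let $V_*=1+\sqrt2\max_{z\in\eta}|v|$, which bounds all reference speeds. At the start of the stage, let $G$ be the set of matched particles in the cell. Let $k$, $k_r$, and $k_s$ be the numbers of DSMC, reference, and spent particles in it, and set $\Pi=\tau V_*k_r^2/n$. We claim that there is a coupling for which the expected number of lost matches is at most
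\begin{equation}\label{5.cell}
  \frac{C\tau}{n}|G|\sum_u(V_*+|v_u|)+\frac{C\tau}{n}V_*k_sk_r+Ck_r\Pi^2,
\end{equation}
where $u$ runs over the unmatched particles of both systems in the cell.

If $\Pi$ exceeds a fixed positive constant, \eqref{5.cell} is at least $|G|$ for large $C$, and any coupling will do. Suppose next that \eqref{5.prob} has to be normalized for some pair in $G$. Then $\tau V_*k/n\ge 1/C$. If $k\le 2k_r$, we are in the previous case. Otherwise, at least $k/2$ DSMC particles are unmatched, and the first term in \eqref{5.cell} is at least $|G|$ for large $C$. Thus, we may assume that $\Pi$ is small and that no pair in $G$ requires normalization.

In each system, we list the collisions of this stage between two fresh particles of $G$, together with their parameters. Let $\varpi$ be the measure $(\tau/n)B\d\sigma$ on the possible entries. Its total mass satisfies $|\varpi|\le C\Pi$. In both systems, the list is empty with probability at least $1-|\varpi|$. Moreover, the law of the list, restricted to lists with one entry, is at least $(1-C\Pi)\varpi$. For the reference process, this follows from the event that the cell has exactly one proposal between fresh particles in this stage. For the pairing scheme, an entry occurs with intensity $\varpi$. Given this entry, any disjoint pair is chosen with probability $1/(k'-2)\le 3/k'$, so a further entry occurs with probability at most $3|\varpi|$.

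Consequently, the two lists can be coupled to agree with probability at least $1-C\Pi^2$. We complete the stage in each system according to its conditional law given the list. If the lists differ, all matches in $G$ are given up. If they agree, a match is lost only when the particle takes part in a collision outside the list. Such a collision involves an unmatched or a spent particle. In either system, a given pair collides with probability at most $(\tau/n)\int B\d\sigma$, evaluated at the start of the stage. This proves \eqref{5.cell}.

{\em Step 2: Summation.} We define $U$ and $\G$ as in the proof of Proposition \ref{prop.stab}, and \eqref{3.en} holds on $\G$ for the same reason. On $\G$, we have $V_*\le CV$ and $|G|\le k_r\le n(O+K)\le C\ell$. We sum \eqref{5.cell} over all cells and stages. The first term gives at most $C\delta VL|U|$, by Lemma \ref{lem.path} with the velocities frozen during each stage. The second term gives at most $C\delta V\ell N_s$, and the third one at most
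$$
  CJh^{-3}\tau^2V^2\ell^5\le CN\delta h\ell^6\le CN\delta^2.
$$
On $\G^c$, we bound each conditional expectation by $|G|$ instead. The sum is then at most $J\eta(\X)$, and $\E(J\eta(\X)1_{\G^c})\le CJ/N\le C$. We obtain the same inequality for $\E|U|$ as before. Thus, Proposition \ref{prop.stab} holds, and Section \ref{sec.proof} applies without change.
\end{proof}


\begin{appendix}
\section{Auxiliary results}\label{app}

Let $\lambda\ge 0$ be integrable on $\X$ and $\eta=\Poi(\lambda)$. The Mecke formula \cite[Chapter 4]{LaPe17} states that, for nonnegative or integrable $H$,
\begin{equation}\label{A.mecke}
  \E\sum_{z_1,\ldots,z_k\in\eta}^{\neq}H\Big(z_1,\ldots,z_k,\eta-\sum_{i=1}^k[z_i]\Big)
  =\int\E H(z_1,\ldots,z_k,\eta)\prod_{i=1}^k\lambda(z_i)\d z_i,
\end{equation}
where the sum is over ordered tuples of distinct points. For functionals that also depend on the proposals, we apply it to their conditional expectation given $\eta$. In particular,
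\begin{equation}\label{A.var}
  \E\sum_{z\in\eta}\phi(z)=\int\phi\lambda\,\d z,\quad
  \operatorname{Var}\sum_{z\in\eta}\phi(z)=\int\phi^2\lambda\,\d z.
\end{equation}
If $X$ is a Poisson variable with mean at most $an$, and if $b\ge ea$ and $n\ge1/\kappa$, Chernoff's bound gives
\begin{equation}\label{A.tail}
  \Prob(X\ge bn)\le(ea/b)^{bn}\le(ea/b)^{b/\kappa}.
\end{equation}
Finally, if $\zeta$ consists of $N$ independent points with density $f$, then
\begin{equation}\label{A.iid}
  \W\big(\zeta,\Poi(N(f+\delta M))\big)\le\sqrt N+N\delta\int M\d z.
\end{equation}
To see this, take the first $N$ and the first $N'$ terms of one independent sequence, where $N'$ is a Poisson variable with mean $N$, and add an independent copy of $\Poi(N\delta M)$ to the second sample.

The following form of Stein's method is known; see \cite{BaBr92,DST16,ScSt14}. We include the short argument.

\begin{lemma}\label{lem.stein}
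Let $\xi$ be a random configuration with $\E\xi(\X)<\infty$. Suppose that
$$
  \bigg|\E\sum_{z\in\xi}F(z,\xi-[z])-\E\int F(z,\xi)\lambda(z)\d z\bigg|\le\Delta
$$
for all measurable $F$ with $|F|\le1$. Then $\W(\xi,\Poi(\lambda))\le\Delta$.
\end{lemma}

\begin{proof}
The cost $\dist$ is a lower semicontinuous metric on the Polish space of configurations. Hence, optimal couplings exist, and $\W(\xi,\eta)$ is the supremum of $|\E\Phi(\xi)-\E\Phi(\eta)|$ over measurable functions $\Phi$ that are $1$-Lipschitz for $\dist$; see \cite[Section 2]{DST16}. By truncation, we may assume that $\Phi$ is bounded.

Let $(\mathcal{P}_s)_{s\ge0}$ be the semigroup of the process in which points are born with intensity $\lambda$ and die independently at rate one. Then $\mathcal{P}_s\Phi\to\E\Phi(\Poi(\lambda))$ as $s\to\infty$. An additional point survives until time $s$ with probability $e^{-s}$. Therefore, $F_s(z,\omega)=\mathcal{P}_s\Phi(\omega+[z])-\mathcal{P}_s\Phi(\omega)$ satisfies $|F_s|\le e^{-s}$. Kolmogorov's equation shows that
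$$
  \bigg|\frac{\d}{\d s}\E\mathcal{P}_s\Phi(\xi)\bigg|
  =\bigg|\E\int F_s(z,\xi)\lambda(z)\d z-\E\sum_{z\in\xi}F_s(z,\xi-[z])\bigg|\le e^{-s}\Delta,
$$
and the lemma follows by integration over $s\in(0,\infty)$.
\end{proof}
\end{appendix}

\end{document}
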